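\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}

\title{Differences and sums in multiplicative groups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that among any $n$ complex numbers, at most $n(2\log n)^{C(r+1)}$ pairs have their difference in a given multiplicative group of rank $r$. The constant $C$ is absolute, and the exponent is optimal up to its value. We also obtain a bound of the optimal shape for the additive energies of subsets of such a group. It implies that $\max(|kA|,|A^{(k)}|)\geq |A|^{c\log k/\log\log k}$ for every finite $A\subseteq\C$, which is the correct order of the exponent. The proofs do not use the subspace theorem.
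\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of a subgroup $\Gamma$ of $\C^\times$ is the dimension of $\Gamma\otimes\Q$. A group of finite rank need not be finitely generated, and it may contain all roots of unity. By the subspace theorem, its elements satisfy few additive relations. However, the estimates that come from the subspace theorem are far from the known examples. In this note we find the correct shape of the estimate in three problems. Throughout, $C$, $c$ and the constants implied by $O(\cdot)$ are positive and absolute.

\begin{theorem*}[Theorem \ref{thm:graph}]
Let $\Gamma\leq\C^\times$ have rank at most $r$, and let $A\subseteq\C$ have $n\geq2$ elements. Then there are at most $n(2\log n)^{C(r+1)}$ pairs $(x,y)\in A^2$ with $x-y\in\Gamma$.
\end{theorem*}

Comparing with intervals of integers, we see that the maximal number of such pairs is $n(\log n)^{\Theta(r)}$ for large $n$ and $1\leq r\leq\sqrt{\log n}$ (Remark \ref{rem:sharp}). One of the ingredients of the proof also yields the following.

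\begin{theorem*}[Theorem \ref{thm:energy}]
Let $S$ be a finite subset of a subgroup of $\C^\times$ of rank at most $r$, and let $k\geq 2$. Then $s_1+\dots+s_k=s_{k+1}+\dots+s_{2k}$ has at most $k^{Ck(r+1)}|S|^k$ solutions in $S$.
\end{theorem*}

Write $kA$ and $A^{(k)}$ for the $k$-fold sum set and product set of $A$.

\begin{theorem*}[Theorem \ref{thm:sumproduct}]
For every finite $A\subseteq\C$ and every $k\geq3$,
\[
\max\bigl(|kA|,|A^{(k)}|\bigr)\geq|A|^{c\log k/\log\log k}.
\]
\end{theorem*}

Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} constructed arbitrarily large sets of reals for which this maximum is at most $|A|^{C\log k/\log\log k}$. So the exponent in the $k$-fold sum-product problem of Erd\H{o}s and Szemer\'edi \cite{ES} is now determined up to a constant factor, both over $\R$ and over $\C$.

The graph of differences was studied by Ruzsa \cite{Ruzsa} for $S$-units in $\Q$. Schwartz \cite{Schwartz}, for subgroups of the unit circle, and Roche-Newton and Zhelezov \cite{RZ}, in general, bounded its number of edges by $O_\varepsilon(n^{1+\varepsilon})$ when $r\leq c(\varepsilon)\log n$. They count paths and apply the bound of Amoroso and Viada \cite{AV} for linear equations in multiplicative groups. For fixed $r$ this method gives $n\exp((\log n)^{4/5+o(1)})$, which to our knowledge was the best general bound, and it leaves open whether the truth is polylogarithmic in the average degree. (When $r$ is of order $\log n$, their bound remains stronger than ours.) For integers, the energy estimate is due to Chang \cite{Chang}. Over $\C$, the subspace theorem gives it with $\exp(k^{O(1)}(r+1))$ in place of $k^{Ck(r+1)}$; see \cite{AV}, and \cite{Chipeniuk, Mudgal} for results of this kind. Bourgain and Chang proved that the sum-product exponent tends to infinity with $k$ for integers \cite{BC1} and for algebraic numbers of bounded degree \cite{BC2}. P\'alv\"olgyi and Zhelezov \cite{PZ} obtained the exponent $c\log k/\log\log k$ for integers. For real and complex sets, the approach of Mudgal \cite{Mudgal}, which combines \cite{GGMT} with the subspace theorem, gives a small power of $\log k$.

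Several of our tools are known. Lemma \ref{lem:equi} is a quantitative case of Bilu's equidistribution theorem \cite{Bilu, FRL}, and Lemma \ref{lem:smallgraph} uses the path counting of \cite{Schwartz, RZ}. Lemma \ref{lem:scales} is the familiar device of recording the radii at which a ball doubles in size (see e.g.~\cite{KLMN}). It plays the role of the dyadic decompositions in the almost linear Zarankiewicz bounds for semilinear relations over ordered and valued vector spaces \cite{BCSTT, GMTY}. Lemma \ref{lem:split} is Chang's argument \cite{Chang}, the use of \cite{BSS} to select sampling points is as in \cite{LT}, and the deduction in Section \ref{sec:sumproduct} follows \cite{BC1, PZ, Mudgal}. The main new step is the gap principle of Proposition \ref{prop:gap}, which applies the product formula to a whole connected subgraph, together with the count based on it.

The last section lists some problems that remain.

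\section{Vanishing sums of numbers of small height}

\subsection{Heights}
Let $F$ be a number field. For a place $v$ of $F$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value on $\Q$, and put $w_v=[F_v:\Q_v]/[F:\Q]$. The archimedean weights add up to $1$. For $\alpha\in F^\times$, the product formula and the logarithmic Weil height read
\[
\sum_v w_v\log|\alpha|_v=0,\qquad h(\alpha)=\frac12\sum_v w_v\bigl|\log|\alpha|_v\bigr|.
\]
In particular, the mean of $|\log|\sigma\alpha||$ over the embeddings $\sigma:F\to\C$ is at most $2h(\alpha)$, with equality if $\alpha$ is an algebraic unit. We need only a weak form of Dobrowolski's theorem.

\begin{fact}[\cite{Dob}]\label{fac:dob}
If $\alpha\neq0$ is algebraic of degree $d$ and is not a root of unity, then $h(\alpha)\geq c/d^2$.
\end{fact}

\begin{remark}\label{rem:special}
Let $A\subseteq\C$ and $S\subseteq\C^\times$ be finite. Consider the $\Q$-algebra generated by $A$, $S$, the inverses of the elements of $S$, and the inverses of the non-zero elements of $A-A$. By the Nullstellensatz it has a homomorphism to a number field. This map is injective on $A$, preserves additive relations, and does not increase the rank of the group generated by $S$. Hence it is enough to prove Theorems \ref{thm:graph} and \ref{thm:energy} inside a number field.
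\end{remark}

\subsection{Equidistribution}
For algebraic $\alpha\neq0$, let $m(\alpha)$ be the mean of $z/|z|$ over the complex conjugates $z$ of $\alpha$, that is, over the roots of its minimal polynomial.

\begin{lemma}\label{lem:equi}
If $\alpha$ has degree $d$ and $0<\delta\leq1/2$, then
\[
|m(\alpha)|^2\leq2\delta+\frac{2\log(1/\delta)}{d}+\frac{6h(\alpha)}{\delta}.
\]
\end{lemma}

\begin{proof}
Let $a_dX^d+\dots+a_0$ be the minimal polynomial of $\alpha$ over $\Z$. Write its roots as $z_i=e^{s_i}u_i$, with $s_i\in\R$ and $|u_i|=1$, and put $h=h(\alpha)$. Then $\log|a_0a_d|\leq2dh$, $\sum_i|s_i|\leq2dh$ and $\sum_is_i=\log|a_0/a_d|$. We have $|z_i-z_j|^2=e^{s_i+s_j}D_{ij}$, where
\[
D_{ij}=4\sinh^2\Bigl(\frac{s_i-s_j}{2}\Bigr)+|u_i-u_j|^2 .
\]
The discriminant is a non-zero integer, so
\begin{equation}\label{eq:disc}
0\leq2(d-1)\log|a_0a_d|+\sum_{i\neq j}\log D_{ij}\leq4d^2h+\sum_{i\neq j}\log D_{ij}.
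\end{equation}
Let $\rho=1-\delta$, so that $|1-\rho u_i\bar u_j|^2=\delta^2+\rho|u_i-u_j|^2$. For real $x$,
\[
1+4\delta^{-2}\sinh^2(x/2)\leq1+4\sinh^2\bigl(x/(2\delta)\bigr)\leq e^{|x|/\delta}.
\]
It follows that $D_{ij}\leq\rho^{-1}|1-\rho u_i\bar u_j|^2e^{(|s_i|+|s_j|)/\delta}$. Moreover,
\[
\sum_{i,j}\log|1-\rho u_i\bar u_j|^2=-2\sum_{t\geq1}\frac{\rho^t}{t}\Bigl|\sum_iu_i^t\Bigr|^2\leq-d^2|m(\alpha)|^2,
\]
and the terms with $i=j$ contribute $-2d\log(1/\delta)$ to the left-hand side. As $-\log\rho\leq2\delta$, we get
\[
\sum_{i\neq j}\log D_{ij}\leq2\delta d^2-d^2|m(\alpha)|^2+2d\log(1/\delta)+4d^2h/\delta.
\]
Now substitute this in \eqref{eq:disc} and use $4h\leq2h/\delta$.
\end{proof}

\subsection{Vanishing sums}
The next statement is an analogue of Mann's theorem on roots of unity \cite{Mann}. What matters for us is that both of its bounds are polynomial in $k$.

\begin{prop}\label{prop:vanish}
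There is a positive integer $C_0$ such that for each $k\geq2$ there is a set $U_k$ of at most $k^{C_0}$ roots of unity, closed under negation and inversion, with the following property. If $\alpha_1,\dots,\alpha_k$ are non-zero algebraic numbers with sum $0$, and $h(\alpha_j/\alpha_1)\leq k^{-C_0}$ for all $j$, then $\alpha_j/\alpha_1\in U_k$ for some $j\geq2$.
\end{prop}

\begin{proof}
Let $U_k$ consist of the roots of unity of degree at most $D=16k^2\log(32k^2)$. Their orders are at most $2D^2$, so $|U_k|\leq k^{O(1)}$. Take $C_0$ large and put $\varepsilon=k^{-C_0}$.

We may assume that $\alpha_1=1$. For an embedding $\sigma$ of $\Q(\alpha_1,\dots,\alpha_k)$ in $\C$, let $\eta_\sigma=\max_j|\log|\sigma\alpha_j||$. Then
\[
\Bigl|\sum_j\frac{\sigma\alpha_j}{|\sigma\alpha_j|}\Bigr|\leq2k\eta_\sigma .
\]
Indeed, this is trivial if $\eta_\sigma>1$, and otherwise the $j$th term is within $2\eta_\sigma$ of $\sigma\alpha_j$. The mean of $\eta_\sigma$ is at most $2k\varepsilon$, so averaging gives $|1+\sum_{j\geq2}m(\alpha_j)|\leq4k^2\varepsilon\leq1/2$. Thus $|m(\alpha_j)|\geq1/(2k)$ for some $j\geq2$.

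Let $d$ be the degree of this $\alpha_j$, and apply Lemma \ref{lem:equi} with $\delta=1/(32k^2)$. The first and the last term in that lemma are each at most $1/(16k^2)$. Hence $2\log(1/\delta)/d\geq1/(8k^2)$, that is, $d\leq D$. Since $\varepsilon<c/D^2$ for large $C_0$, Fact \ref{fac:dob} shows that $\alpha_j\in U_k$.
\end{proof}

If the vertices of a graph are numbers, the \emph{difference} of an edge $xy$ is $x-y$. It is defined up to sign, which affects neither heights nor absolute values.

\begin{lemma}\label{lem:smallgraph}
Let $L\geq2$ be an integer and let $G$ be a graph on at most $2^L$ algebraic numbers. Suppose that the quotient of any two edge differences has height at most $(2L+2)^{-C_0}$. Then $G$ has an orientation in which all out-degrees are at most $L^{O(1)}$.
\end{lemma}

\begin{proof}
Put $k=L+1$ and $U=U_{2k}$. It suffices to show that every non-empty subgraph has minimum degree $D<3k|U|$, since we can then remove the vertices one at a time. Assume that $D\geq k|U|$, and fix a vertex of the subgraph. Consider the walks of length $k$ starting from it in which no two steps have their quotient in $U$. There are at least $(D-k|U|)^k$ of them.

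Suppose that two such walks, with steps $\gamma_i$ and $\gamma_i'$, have the same endpoint. Apply Proposition \ref{prop:vanish} to $\sum_i\gamma'_i-\sum_i\gamma_i=0$, with each $\gamma_i'$ in turn as the first term. We find that every $\gamma'_i$ lies in $\bigcup_jU\gamma_j$. So at most $(k|U|)^k$ of the walks end at any given vertex. Therefore $(D-k|U|)^k\leq2^L(k|U|)^k$, and $D<3k|U|$.
\end{proof}

\section{An almost linear bound for difference graphs}

\subsection{The statement}

\begin{theorem}\label{thm:graph}
Let $\Gamma\leq\C^\times$ have rank at most $r$, and let $A\subseteq\C$ have $n\geq2$ elements. Then
\[
\bigl|\{(x,y)\in A^2:x-y\in\Gamma\}\bigr|\leq n(2\log n)^{C(r+1)}.
\]
\end{theorem}

\begin{remark}\label{rem:sharp}
Let $A=\{1,\dots,n\}$, and let $\Gamma$ be generated by the first $r\geq1$ primes $p_1,\dots,p_r$. At least $\bigl(\log(n/2)/(r\log p_r)\bigr)^r$ integers of $\Gamma$ lie in $[1,n/2]$, and each is a difference in at least $n/2$ ways. This gives $\gg_r n(\log n)^r$ pairs for fixed $r$, and at least $n(\log n)^{r/3}$ pairs when $n$ is large and $r\leq\sqrt{\log n}$.
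\end{remark}

The proof occupies the remainder of this section. By Remark \ref{rem:special} we may work in a number field $F$. We may assume that $r+1\leq\log n$, since otherwise the bound is trivial for $C\geq4$. Let $G$ be the graph on $A$ in which $x$ and $y$ are adjacent when $x-y\in\pm\Gamma$, and put
\[
L=\max\bigl(2^{12},\lceil\log_2n\rceil\bigr),\qquad Q=L^7 .
\]
We have to show that $|E(G)|\leq nL^{O(r+1)}$.

The plan is to give each edge a label in $\R^r$ and each vertex a centre in $\R^r$. The product formula will show that a connected subgraph whose labels are close together has few vertices whose centres are far from those labels. We then count the edges scale by scale.

\subsection{Critical scales}

\begin{defn}
Let $d$ be a pseudometric on a set of $n$ points. For a point $x$ and $t\in\R$, let $N_x(t)$ be the number of points $z$ with $d(x,z)\leq e^t$. The set $T(x)$ of \emph{critical scales} of $x$ consists of those $t$ at which $\lfloor\log_2N_x(t)\rfloor$ jumps.
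\end{defn}

Clearly $|T(x)|\leq\log_2n$. If $d$ is a metric and $n\geq2$, then $T(x)$ is non-empty.

\begin{lemma}\label{lem:scales}
\begin{enumerate}
\item Suppose that $t_2\geq t_1+1$, that $d(x,y)\leq e^{t_2-1}$, and that $T(x)\cup T(y)$ is disjoint from $[t_1,t_2]$. Then $d(x,y)\leq2e^{t_1}$.
\item If $d(x,y)>0$, then some element of $T(x)\cup T(y)$ is within $1$ of $\log d(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise the balls of radius $e^{t_1}$ around $x$ and $y$ are disjoint. Both lie in the ball of radius $e^{t_2}$ around either point. If, say, $N_x(t_1)\leq N_y(t_1)$, then $N_x(t_2)\geq2N_x(t_1)$, so $x$ has a critical scale in $(t_1,t_2]$.

(2) If not, (1) applies with $t_1=\log d(x,y)-1$ and $t_2=\log d(x,y)+1$. It gives $d(x,y)\leq(2/e)\,d(x,y)$, which is absurd.
\end{proof}

\subsection{Labels}
Let $W_0$ be the real span of the vectors $(\log|x-y|_v)_v$ for $xy\in E(G)$, with the norm $\|u\|_1=\sum_vw_v|u_v|$. Its dimension is at most $r$, and we may assume that it equals $r$. If $r=0$, Lemma \ref{lem:smallgraph} applies to $G$ and we are done. So let $r\geq1$.

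By Auerbach's lemma, $W_0$ has a basis $b^1,\dots,b^r$ of unit vectors such that the coordinates of every $u\in W_0$ are at most $\|u\|_1$ in absolute value. Put $\psi_v=\sum_i|b^i_v|$ if $v$ is non-archimedean, and $\psi_v=1+\sum_i|b^i_v|$ if $v$ is archimedean. Then
\[
|u_v|\leq\psi_v\|u\|_1\quad(u\in W_0),\qquad\sum_vw_v\psi_v=r+1\leq L .
\]
Let $V$ be the finite set of places with $\psi_v>0$. Give it the probability measure $\pi(v)=w_v\psi_v/(r+1)$, and write $\E$ for the corresponding mean. For $v\in V$ define
\[
d_v(x,y)=|x-y|_v^{1/\psi_v}.
\]
This is a metric on $A$, because $\psi_v\geq1$ at the archimedean places. Let $T_v(x)$ be the set of critical scales of $x$ for $d_v$, so that $1\leq|T_v(x)|\leq L$.

For an edge $e=xy$ put $\lambda(e)=(\log d_v(x,y))_{v\in V}$. These vectors span an $r$-dimensional space $W\subseteq\R^V$. By the product formula and the choice of $\psi$,
\begin{equation}\label{eq:W}
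\E\,u_v=0\quad\text{and}\quad\|u\|_\infty\leq L\,\E|u_v|\qquad(u\in W).
\end{equation}
A place outside $V$ is non-archimedean, and all edge differences have absolute value $1$ at it. Hence the product formula also gives
\begin{equation}\label{eq:product}
\E\log d_v(z,z')\geq0\quad\text{for distinct $z,z'$ in one component of $G$.}
\end{equation}

\begin{defn}
Put $\delta=1/(8L^2)$. For an edge $e$ with an endpoint $z$, the \emph{clearance} $\kappa(e,z)$ is the least $t\geq0$ such that
\[
\pi\{v:\dist(\lambda_v(e),T_v(z))>t\}\leq\delta .
\]
An edge $e$ is \emph{exceptional at $v$} if $\dist(\lambda_v(e),T_v(z))>\kappa(e,z)$ for one of its endpoints $z$.
\end{defn}

By minimality, $\dist(\lambda_v(e),T_v(z))\geq\kappa(e,z)$ on a set of places of measure greater than $\delta$.

\begin{lemma}\label{lem:places}
There are $v_1,\dots,v_r\in V$ such that $\|u\|_\infty\leq2L^2\max_i|u_{v_i}|$ for all $u\in W$, and at least half of the edges are exceptional at none of the $v_i$.
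\end{lemma}

\begin{proof}
Let $V_0$ be the set of places at which more than $|E(G)|/(2r)$ edges are exceptional. Each edge is exceptional on a set of measure at most $2\delta$, so $\pi(V_0)\leq4r\delta\leq1/(2L)$. By \eqref{eq:W}, we have $\max_{v\notin V_0}|u_v|\geq\|u\|_\infty/(2L)$ for $u\in W$. In particular, the functionals $u\mapsto u_v$ with $v\notin V_0$ span the dual of $W$. Choose $r$ of them, at places $v_1,\dots,v_r$, whose determinant has the largest absolute value. By Cramer's rule, each of the others is a combination of these with coefficients in $[-1,1]$. Hence $\max_{v\notin V_0}|u_v|\leq r\max_i|u_{v_i}|$, and both claims follow.
\end{proof}

The \emph{label} of an edge $e$ is $\ell(e)=(\lambda_{v_1}(e),\dots,\lambda_{v_r}(e))\in\R^r$. Norms and diameters in $\R^r$ refer to the maximum norm. For edges $e=xy$ and $e'=x'y'$ we have
\begin{equation}\label{eq:height}
h\Bigl(\frac{x-y}{x'-y'}\Bigr)=\frac{r+1}{2}\,\E|\lambda_v(e)-\lambda_v(e')|\leq L^3\|\ell(e)-\ell(e')\| .
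\end{equation}

\subsection{A gap principle}

\begin{prop}\label{prop:gap}
Let $s\geq L$, and let $H$ be a connected subgraph of $G$ whose set of labels has diameter at most $s$. Then fewer than $16L^2$ vertices $z$ are incident to an edge $e$ of $H$ with $\kappa(e,z)\geq Qs$.
\end{prop}

\begin{proof}
Fix an edge $e_0$ of $H$, and put $u=\lambda(e_0)$, $s'=2L^2s$ and $t=Qs$. By Lemma \ref{lem:places}, $\|\lambda(e)-u\|_\infty\leq s'$ for every edge $e$ of $H$. Any two distinct vertices $z,z'$ of $H$ are joined by a path of length less than $n$, so
\begin{equation}\label{eq:box}
\log d_v(z,z')\leq u_v+s'+\log n\leq u_v+2s'\qquad(v\in V).
\end{equation}

Let $z$ be a vertex as in the statement. Since $t-s'>t/2$, there is a set $V_z\subseteq V$ of measure greater than $\delta$ such that $T_v(z)$ is disjoint from $[u_v-t/2,u_v+t/2]$ for all $v\in V_z$. Let $z'$ be a second such vertex. As $2s'\leq t/2-1$, Lemma \ref{lem:scales}(1) improves \eqref{eq:box} to
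\[
\log d_v(z,z')\leq u_v-t/2+\log2\leq u_v-t/4\qquad(v\in V_z\cap V_{z'}).
\]
Take the mean over $v$ and use \eqref{eq:W} and \eqref{eq:product}. This gives $0\leq2s'-\pi(V_z\cap V_{z'})\,t/4$, that is, $\pi(V_z\cap V_{z'})\leq16L^{-5}$.

If there were $16L^2$ such vertices, the union of their sets $V_z$ would have measure at least
\[
16L^2\delta-\tfrac12(16L^2)^2\cdot16L^{-5}=2-2^{11}/L>1,
\]
a contradiction.
\end{proof}

\subsection{Centres}
Call a subgraph $G''$ of $G'\subseteq G$ \emph{substantial} if $|E(G')|\leq L^{O(r)}(|E(G'')|+n)$. We may pass to a substantial subgraph a bounded number of times. Labels and clearances keep the values that they have in $G$. In a bipartite graph with sides $X$ and $Y$, the notation $xy$ for an edge means that $x\in X$ and $y\in Y$.

\begin{lemma}\label{lem:centres}
There are a substantial bipartite subgraph $G_1$ of $G$ with sides $X$ and $Y$, a \emph{centre} $c(z)\in\R^r$ for each vertex $z$, and a partition $\{1,\dots,r\}=I\sqcup J$, such that for every edge $e=xy$ of $G_1$:
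\begin{enumerate}
\item $\|\ell(e)-c(z)\|\leq\kappa(e,z)$ for both $z\in\{x,y\}$;
\item $|\ell_i(e)-c_i(x)|\leq1$ for $i\in I$, and $|\ell_j(e)-c_j(y)|\leq1$ for $j\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep the edges that are exceptional at none of the $v_i$, and take a bipartite subgraph containing at least half of them. Choose the points $c(z)\in\prod_iT_{v_i}(z)$ uniformly and independently at random. Keep an edge $e$ if, for both endpoints $z$ and all $i$, the number $c_i(z)$ is an element of $T_{v_i}(z)$ nearest to $\ell_i(e)$. This has probability at least $L^{-2r}$, so some choice keeps at least that proportion of the edges. These edges satisfy (1). By Lemma \ref{lem:scales}(2), each of them satisfies (2) for some partition. We take the most frequent of the $2^r$ partitions.
\end{proof}

For an edge $e$ of $G_1$ with an endpoint $z$, put
\[
\tau(e,z)=\max\bigl(1,\|\ell(e)-c(z)\|\bigr).
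\]
Thus $\kappa(e,z)\geq\tau(e,z)$ whenever $\tau(e,z)>1$.

\begin{lemma}\label{lem:local}
The graph $G_1$ has a substantial subgraph $G_2$ with the following property. Let $z$ be a vertex, let $t\geq1$, and let $B\subseteq\R^r$ have diameter at most $L^{10}t$. Then at most $L^{O(r)}$ edges $e$ of $G_2$ join $z$ to a vertex $z'$ and satisfy $\ell(e)\in B$ and $\tau(e,z')\geq t$.
\end{lemma}

\begin{proof}
Partition $\R^r$ into cubes of side $L^{-3}(2L+2)^{-C_0}$. By \eqref{eq:height}, Lemma \ref{lem:smallgraph} applies to the edges with labels in any one cube. So we can orient $G_1$ in such a way that each vertex has at most $L^{O(1)}$ outgoing edges with labels in each cube. By symmetry, assume that at least half of the edges are directed out of $Y$, and keep only those. Then:
\begin{itemize}
\item[$(*)$] each $y\in Y$ has at most $L^{O(r)}$ edges with labels in any given set of diameter at most $L^{18}$.
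\end{itemize}
Now delete the edges $e=xy$ with $\tau(e,y)<L^8$. By $(*)$ there are at most $nL^{O(r)}$ of them. Let $G_2$ be the remaining graph.

Suppose first that $t\geq L^8$. Cut $B$ into $L^{O(r)}$ sets of diameter at most $s=t/Q$, and note that $s\geq L$. The edges in question with labels in one of these sets form a star, and each leaf $z'$ has $\kappa(e,z')\geq t=Qs$. By Proposition \ref{prop:gap} the star has fewer than $16L^2$ leaves.

If $t<L^8$ and $z\in Y$, use $(*)$. If $t<L^8$ and $z\in X$, then every edge at $z$ has $\tau(e,z')\geq L^8$, so the first case applies with $L^8$ in place of $t$.
\end{proof}

For $e=xy$ write $a(e)=\tau(e,x)$ and $b(e)=\tau(e,y)$. Say that a positive function on the edges is \emph{steady on $X$} if, for every $x\in X$, its values on the edges at $x$ are within a factor $L$ of each other. Steadiness on $Y$ is defined in the same way.

\begin{lemma}\label{lem:steady}
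The graph $G_2$ has a substantial subgraph $G_3$ in which each of $a$ and $b$ is steady on at least one of the two sides.
\end{lemma}

\begin{proof}
Consider the pseudometric $d(z,z')=\max_{j\in J}|c_j(z)-c_j(z')|$, taken to be zero if $J$ is empty. Let $T'(z)$ consist of $0$ and the critical scales of $z$ for $d$. By Lemma \ref{lem:centres}(2), for $e=xy$ the number $a(e)$ is within a factor $2$ of $\max(1,d(x,y))$. So by Lemma \ref{lem:scales}(2), $\log a(e)$ is within $2$ of an element of $T'(x)$ or of $T'(y)$.

One side supplies such an element for at least half of the edges, and we keep those edges. At each vertex $z$ of that side, we then keep only the edges that use the most frequent element of $T'(z)$. This loses a further factor of at most $L+1$. Since $e^4<L$, the function $a$ is now steady on that side. Repeat the argument for $b$, with $I$ in place of $J$.
\end{proof}

\subsection{Counting the edges}

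\begin{proof}[Proof of Theorem \ref{thm:graph}]
The conclusions of Lemmas \ref{lem:centres}--\ref{lem:steady} are symmetric in the two sides and pass to subgraphs. So, discarding at most half of the edges, we may assume that $a(e)\leq b(e)$ for every edge of $G_3$. We ignore isolated vertices.

\medskip
\noindent\textbf{Case 1: at least one of $a$, $b$ is steady on $X$.}
Fix $x\in X$, and let $t$ be the least value of that function on the edges at $x$. Every edge $e$ at $x$ has $a(e)\leq Lt$ and $b(e)\geq t$. Its label is therefore within $Lt$ of $c(x)$, and Lemma \ref{lem:local} shows that $x$ has degree at most $L^{O(r)}$.

\medskip
\noindent\textbf{Case 2: both $a$ and $b$ are steady on $Y$.}
Put $R=3Q$. The half-open cubes of the grid $R^j\Z^r$ will be called \emph{cubes of level $j$}. These partitions are nested. We say that $x\in X$ \emph{lies in} a cube if $c(x)$ does.

For $y\in Y$, let $a_y$ and $b_y$ be the least values of $a$ and $b$ on the edges at $y$. Let $p(y)\geq1$ be the least integer with $R^{p(y)}\geq La_y$, and put $q(y)=\max(p(y),\lfloor\log_Rb_y\rfloor)$. Every edge $e=xy$ satisfies
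\begin{equation}\label{eq:near}
\|\ell(e)-c(x)\|\leq R^{p(y)},\qquad\|c(x)-c(y)\|\leq2b(e)\leq2LR^{q(y)+1}.
\end{equation}
Consider the edges from $y$ to the vertices lying in a given cube of level $p(y)$. Their labels form a set of diameter at most $3R^{p(y)}\leq L^9a_y$, and they all have $a(e)\geq a_y$. By Lemma \ref{lem:local} there are at most $L^{O(r)}$ of them. Passing to a substantial subgraph, we may thus assume that $y$ has at most one neighbour in each cube of level $p(y)$.

We now pair off the neighbours of $y$. For $j=p(y)+1,\dots,q(y)$ in turn, and in each cube of level $j$, divide the still unpaired neighbours of $y$ into pairs, leaving at most one. If $x$ and $x'$ are paired at step $j$, call the path $xyx'$ a \emph{link of level $j$}, with \emph{ends} $x,x'$ and \emph{middle} $y$. Before step $j$, each cube of level $j-1$ contains at most one unpaired neighbour of $y$. Consequently:
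\begin{enumerate}
\item[(i)] the two ends of a link of level $j$ lie in the same cube of level $j$, but in different cubes of level $j-1$;
\item[(ii)] for given $y$ and $j$, a cube of level $j-1$ contains at most one end of a link of level $j$ with middle $y$;
\item[(iii)] each edge $e=xy$ of a link of level $j$ has $\|\ell(e)-c(x)\|\leq R^{j-1}$ and $\kappa(e,y)\geq b_y\geq R^j$.
\end{enumerate}
At the end, $y$ has at most one unpaired neighbour in each cube of level $q(y)$. By \eqref{eq:near}, it has at most $L^{O(r)}$ unpaired neighbours in all. It remains to count the links.

Let $P_j$ be the partition of $X$ into the connected components of the graph that joins the two ends of each link of level at most $j$. By (i), each class of $P_j$ lies in a single cube of level $j$. Fix $j\geq2$ and a class $Z\in P_{j-1}$. Let $H$ consist of the links of level less than $j$ with ends in $Z$, together with those edges of links of level $j$ that have an endpoint in $Z$. This subgraph of $G$ is connected. By (iii), its labels form a set of diameter at most $s=3R^{j-1}$. We have $s\geq L$ and $Qs=R^j$. So Proposition \ref{prop:gap} and (iii) show that fewer than $16L^2$ vertices $y$ are middles of links of level $j$ with an end in $Z$. By (ii), fewer than $16L^2$ links of level $j$ have an end in $Z$.

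Let $t_j$ be the number of classes of $P_{j-1}$ that contain an end of a link of level $j$. By (i), the two ends of such a link belong to different classes. Hence there are at most $8L^2t_j$ links of level $j$. Also, each of the $t_j$ classes is merged with another one in $P_j$, so $|P_{j-1}|-|P_j|\geq t_j/2$. Summing over $j$, there are at most $16L^2n$ links in total.

\medskip
In both cases $|E(G)|\leq nL^{O(r)}$. As $L\leq(2\log n)^{O(1)}$, the theorem follows.
\end{proof}

\section{Additive energy in groups of finite rank}

\subsection{The statement}

\begin{defn}
Let $S\subseteq\C$ be finite and let $k\geq2$. For $f:S\to\R_{\geq0}$ put
\[
E_k(f)=\sum_{s_1+\dots+s_k=s_{k+1}+\dots+s_{2k}}f(s_1)\cdots f(s_{2k}).
\]
Let $\Lambda_k(S)$ be the least constant such that $E_k(f)^{1/k}\leq\Lambda_k(S)\sum_sf(s)^2$ for all such $f$.
\end{defn}

The quantity $\Lambda_k(S)$ is monotone in $S$, invariant under dilation, and equal to $1$ for singletons. We have $E_k(f)=\|\hat f\|_{2k}^{2k}$, where the Fourier transform is taken on the discrete additive group generated by $S$. So $\Lambda_k(S)^{1/2}$ is the $\Lambda(2k)$-constant of $S$. By the Cauchy--Schwarz inequality, for non-empty $S$,
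\begin{equation}\label{eq:sumset}
|kS|\geq\bigl(|S|/\Lambda_k(S)\bigr)^k .
\end{equation}

\begin{theorem}\label{thm:energy}
If a finite set $S$ is contained in a coset of a subgroup of $\C^\times$ of rank at most $r$, then $\Lambda_k(S)\leq k^{C(r+1)}$ for all $k\geq2$.
\end{theorem}

\begin{remark}
The exponent has to be linear in $r$. Let $S$ be the set of integers in $[1,e^k]$ composed of the first $r$ primes. Then $|kS|\leq ke^k$, so \eqref{eq:sumset} gives $\Lambda_k(S)\geq|S|/(2e)\gg_rk^r$.
\end{remark}

\subsection{Splitting at a place}

\begin{lemma}\label{lem:split}
Let $S=S_1\sqcup\dots\sqcup S_N$ and $\Lambda=\max_j\Lambda_k(S_j)$.
\begin{enumerate}
\item $\Lambda_k(S)\leq N\Lambda$.
\item Suppose that in every solution of $s_1+\dots+s_k=s_{k+1}+\dots+s_{2k}$ in $S$, two of the $2k$ terms lie in the same part. Then $\Lambda_k(S)\leq2k^2\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
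Let $f_j$ be the restriction of $f$ to $S_j$. Then (1) follows from $\|\hat f\|_{2k}^2\leq N\sum_j\|\hat f_j\|_{2k}^2$. For (2), sum over the positions of the two terms and over their common part. H\"older's inequality gives
\[
\|\hat f\|_{2k}^{2k}\leq\binom{2k}{2}\sum_j\int|\hat f_j|^2|\hat f|^{2k-2}\leq2k^2\|\hat f\|_{2k}^{2k-2}\sum_j\|\hat f_j\|_{2k}^2 ,
\]
and the last sum is at most $\Lambda\sum_sf(s)^2$.
\end{proof}

\begin{lemma}\label{lem:oneplace}
Let $F$ be a number field and let $S\subseteq F^\times$ be finite. Put $\varepsilon=\frac12(2k)^{-C_0}$. Partition $S$ either according to $|s|_v$, for a non-archimedean place $v$, or according to $\lfloor\varepsilon^{-1}\log|\sigma s|\rfloor$, for an embedding $\sigma:F\to\C$. Then $\Lambda_k(S)\leq k^{O(1)}\max_j\Lambda_k(S_j)$, where the $S_j$ are the parts.
\end{lemma}

\begin{proof}
In a vanishing sum, the largest non-archimedean absolute value is attained at least twice. So Lemma \ref{lem:split}(2) covers the first case.

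In the second case, group the parts by the residue of $\lfloor\varepsilon^{-1}\log|\sigma s|\rfloor$ modulo $N=\lceil\varepsilon^{-1}\log2k\rceil+1$. Within one group, the values $|\sigma s|$ on different parts differ by a factor greater than $2k$. In a vanishing sum of $2k$ terms, the two largest terms differ in absolute value by a factor less than $2k$. Hence Lemma \ref{lem:split}(2) applies to each group, and Lemma \ref{lem:split}(1) combines the $N\leq k^{O(1)}$ groups.
\end{proof}

\subsection{Proof of the energy bound}
The choice of places in Lemma \ref{lem:places} loses a power of $r$, which we cannot afford here. We use the following theorem instead.

\begin{fact}[Batson--Spielman--Srivastava \cite{BSS}]\label{fac:bss}
Let $x_1,\dots,x_N\in\R^m$. There are $t_1,\dots,t_N\geq0$, at most $4m$ of them non-zero, such that for all $u\in\R^m$,
\[
\sum_i\langle x_i,u\rangle^2\leq\sum_it_i\langle x_i,u\rangle^2\leq9\sum_i\langle x_i,u\rangle^2 .
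\]
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
After a dilation and Remark \ref{rem:special}, we may assume that $S\subseteq\Gamma\leq F^\times$, where $F$ is a number field and $\Gamma$ has rank at most $r$.

The non-archimedean valuations define linear functionals on $\Gamma\otimes\Q$. Choose at most $r$ places whose functionals span all the others. An element of $\Gamma$ with absolute value $1$ at these places is an algebraic unit.

Next, consider the real functions on the set of embeddings of $F$. Let $W'$ be spanned by the constant function $1$ and the functions $\sigma\mapsto\log|\sigma\gamma|$ for $\gamma\in\Gamma$, so that $\dim W'\leq r+1$. Apply Fact \ref{fac:bss} to the evaluation functionals on $W'$, and let $\Sigma$ be the set of embeddings with $t_\sigma\neq0$. Then $|\Sigma|\leq4(r+1)$. The upper inequality for $u=1$ gives $\sum_\sigma t_\sigma\leq9[F:\Q]$. The lower one then gives, for all $u\in W'$,
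\begin{equation}\label{eq:sample}
\frac{1}{[F:\Q]}\sum_\sigma|u(\sigma)|\leq\Bigl(\frac{1}{[F:\Q]}\sum_\sigma u(\sigma)^2\Bigr)^{1/2}\leq3\max_{\sigma\in\Sigma}|u(\sigma)| .
\end{equation}

Apply Lemma \ref{lem:oneplace} successively at the chosen non-archimedean places and at the embeddings in $\Sigma$. We obtain $\Lambda_k(S)\leq k^{O(r+1)}\Lambda_k(S')$ for some part $S'$ of the common refinement of these partitions. If $s,s'\in S'$, then $s/s'$ is an algebraic unit and $|\log|\sigma(s/s')||<\varepsilon$ for all $\sigma\in\Sigma$. By \eqref{eq:sample}, $h(s/s')\leq3\varepsilon/2\leq(2k)^{-C_0}$.

Join two distinct elements of $S'$ if their quotient lies in $U_{2k}$. This graph has a proper colouring with $|U_{2k}|+1\leq k^{O(1)}$ colours. By Proposition \ref{prop:vanish}, every solution of $s_1+\dots+s_k=s_{k+1}+\dots+s_{2k}$ within a colour class has two equal terms. Lemma \ref{lem:split}(2), applied to the partition into singletons, shows that $\Lambda_k\leq2k^2$ for each colour class. So $\Lambda_k(S')\leq k^{O(1)}$ by Lemma \ref{lem:split}(1).
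\end{proof}

\section{Many sums or many products}\label{sec:sumproduct}

We combine Theorem \ref{thm:energy} with the weak polynomial Freiman--Ruzsa theorem.

\begin{fact}[Gowers--Green--Manners--Tao \cite{GGMT}]\label{fac:pfr}
Let $K\geq2$, and let $B\subseteq\Z^D$ be a finite non-empty set with $|B+B|\leq K|B|$. Then $B$ has a subset of size at least $K^{-C}|B|$ whose affine span has dimension at most $C\log K$.
\end{fact}

\begin{prop}\label{prop:fewproducts}
Let $B\subseteq\C^\times$ be finite and non-empty, with $|BB|\leq K|B|$. Then $\Lambda_m(B)\leq m^{C_1\log2K}$ for all $m\geq2$, where $C_1$ is an absolute constant.
\end{prop}

\begin{proof}
The group generated by $B$ is isomorphic to $\Z/N\Z\times\Z^D$ for some $N$ and $D$. Lift $B$ to a set $\tilde B\subseteq\{0,\dots,N-1\}\times\Z^D$. Then $|\tilde B+\tilde B|\leq2K|\tilde B|$. By Fact \ref{fac:pfr}, there is $B'\subseteq B$ of size at least $(2K)^{-C}|B|$ contained in a coset of a group $\Gamma$ of rank at most $C\log2K$.

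If $b_1,\dots,b_t\in B$ lie in distinct cosets of $\Gamma$, then the sets $b_iB'$ are disjoint subsets of $BB$. So $B$ meets at most $(2K)^{C+1}$ cosets of $\Gamma$. Now apply Theorem \ref{thm:energy} and Lemma \ref{lem:split}(1).
\end{proof}

\begin{theorem}\label{thm:sumproduct}
For every finite $A\subseteq\C$ and every $k\geq3$,
\[
\max\bigl(|kA|,|A^{(k)}|\bigr)\geq|A|^{c\log k/\log\log k}.
\]
\end{theorem}

\begin{proof}
Let $n=|A|\geq2$ and $\beta=c\log k/\log\log k$, where $c$ is small. The claim is trivial if $\beta\leq1$, so we may assume that $\beta>1$ and hence that $k$ is large. Since $|kA|\geq k$, we may also assume that $n^\beta>k$, that is,
\begin{equation}\label{eq:large}
\log\log k<c\log n .
\end{equation}
In particular, $A'=A\setminus\{0\}$ has at least $n^{1/2}$ elements.

Suppose that $|A^{(k)}|<n^\beta$, and let $t=\lfloor\log_2k\rfloor\geq\log k$. Among the sets $(A')^{(2^j)}$ with $0\leq j<t$ there is one, say $B$, with $|BB|\leq K|B|$ for $K=n^{\beta/t}$. Put $m=\lceil4\beta\rceil$, so that $2\leq m\leq\log k$. The set $B$ contains a dilate of $A'$. Hence Proposition \ref{prop:fewproducts} and \eqref{eq:large} give
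\[
\log\Lambda_m(A')\leq C_1(\log\log k)\Bigl(\log2+\frac{\beta}{t}\log n\Bigr)\leq2C_1c\log n\leq\frac14\log n .
\]
By \eqref{eq:sumset}, $|kA|\geq|mA'|\geq n^{m/4}\geq n^\beta$.
\end{proof}

\section{Further questions}

We made no attempt to optimize the constants. For fixed rank, Remark \ref{rem:sharp} suggests the following.

\begin{problem}
Can the bound in Theorem \ref{thm:graph} be improved to $O_r\bigl(n(\log n)^{r+O(1)}\bigr)$, still uniformly in $\Gamma$?
\end{problem}

Theorem \ref{thm:graph} is trivial once $r$ exceeds $\log n/\log\log n$, whereas the bound of \cite{RZ} reaches $r=c\log n$. A positive answer to the next question would contain both.

\begin{problem}
Is the number of pairs in Theorem \ref{thm:graph} always at most
\[
n\Bigl(2+\frac{\log n}{r+1}\Bigr)^{C(r+1)}\,?
\]
\end{problem}

Our arguments count additive relations on average. They do not show that an individual equation has finitely many solutions.

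\begin{problem}
Let $\Gamma\leq\C^\times$ have rank $r$ and let $k\geq2$. Does $x_1+\dots+x_k=1$ have at most $k^{Ck(r+1)}$ solutions in $\Gamma$ with no vanishing subsum?
\end{problem}

\end{document}
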